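\documentclass[a4paper,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{lmodern}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmalph}{Theorem}
\newtheorem{coralph}[thmalph]{Corollary}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\theoremstyle{definition}
\newtheorem{rmrk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ran}{ran}
\numberwithin{equation}{section}

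\title{Zeros of twisted Selberg zeta functions\\ and Lyapunov exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a compact hyperbolic surface of genus $g$ and $\chi$ a $d$-dimensional
complex representation of $\pi_1(X)$, with Lyapunov exponents
$\lambda_1\geq\dots\geq\lambda_d$. For every quasi-Fuchsian representation, and
for almost every Hitchin representation, we prove that all but $O(T^{2-c})$ of the
zeros of the twisted Selberg zeta function of height at most $T$ lie within
$\eps$ of the lines $\RE s=\frac12+\lambda_j$, and that each line receives
asymptotically $(g-1)T^2$ zeros. For arbitrary $\chi$, the Lyapunov spectrum bounds
the distribution of the real parts in the convex order. The underlying spectral
results hold on all compact negatively curved manifolds.
\end{abstract}

\noindent{\small\textbf{Mathematics Subject Classification (2020)} ---
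Primary: 11M36; Secondary: 35P20, 37D25, 58J50.}

\section{Introduction}

The non-real zeros of the Selberg zeta function of a compact hyperbolic surface lie
on the line $\RE s=\frac12$, and this remains true after twisting by a unitary
representation. The reason is that they come from the spectrum of a self-adjoint
Laplacian. A non-unitary twist destroys self-adjointness, and the zeros can leave
the line. In this paper we ask where they go. For large classes of representations
we show that the critical line splits into several lines, one for each Lyapunov
exponent of the twisting bundle.

Let $X=\Gamma\backslash\H^2$ be a compact oriented hyperbolic surface of genus $g$
and let $\chi\colon\Gamma\to\GL_d(\C)$ be a representation. For $\RE s\gg0$ put
\[
Z(s;\chi)=\prod_{[\gamma]\text{ prime}}\ \prod_{k=0}^\infty
\det\big(1-\chi(\gamma)e^{-(s+k)l(\gamma)}\big).
\]
Frahm and Spilioti \cite{FS} proved that this function is entire and described its
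zeros through a non-self-adjoint Laplacian on the flat bundle $E_\chi$. Let
$\mathcal Z(T)$ be the multiset of zeros $\rho$ with $0<\IM\rho\leq T$. It has
asymptotically $d(g-1)T^2$ elements.

Parallel transport in $E_\chi$ along a typical geodesic has $d$ exponential growth
rates $\lambda_1\geq\dots\geq\lambda_d$, the \emph{Lyapunov exponents} of $\chi$ on
$X$. We compare the two probability measures
\[
\nu_T=\frac1{\#\mathcal Z(T)}\sum_{\rho\in\mathcal Z(T)}\delta_{\RE\rho-1/2},
\qquad \nu_\chi=\frac1d\sum_{j=1}^d\delta_{\lambda_j}.
\]
Our main results are the following.

\begin{thmalph}[see Theorems~\ref{thm:hyp} and \ref{thm:dom}]\label{A}
Let $\chi$ be either
\begin{enumerate}[(i)]
\item any quasi-Fuchsian representation into $\SL_2(\C)$, or
\item a Hitchin representation into $\SL_d(\R)$ outside a certain set of Lebesgue
measure zero.
\end{enumerate}
For every sufficiently small $\eps>0$ there is $c>0$ such that
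\begin{align*}
\#\big\{\rho\in\mathcal Z(T):|\RE\rho-\tfrac12-\lambda_j|>\eps
\text{ for all }j\big\}&=O(T^{2-c}),\\
\#\big\{\rho\in\mathcal Z(T):|\RE\rho-\tfrac12-\lambda_j|\leq\eps\big\}
&\sim(g-1)T^2\qquad(1\leq j\leq d).
\end{align*}
In particular $\nu_T\to\nu_\chi$.
\end{thmalph}

The simplest case is the holonomy of a second hyperbolic structure $Y$ on the same
marked surface. Let $I(X,Y)$ be Thurston's ratio of the $Y$-length to the
$X$-length of a random $X$-geodesic.

\begin{coralph}\label{B}
If $\chi\colon\Gamma\to\SL_2(\R)$ uniformizes $Y$, the zeros of $Z(s;\chi)$
concentrate on the two lines $\RE s=\frac12(1\pm I(X,Y))$. If $Y\neq X$ in
Teichm\"uller space, all but $O(T^{2-c})$ of the zeros in $\mathcal Z(T)$ lie
outside the strip $0\leq\RE s\leq1$.
\end{coralph}

One half of the comparison needs no hypothesis.

\begin{thmalph}[see Theorem~\ref{thm:convex} and Proposition~\ref{prop:rate}]\label{C}
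For every $\chi$ and every convex function $f$ on $\R$,
\[
\limsup_{T\to\infty}\int f\,d\nu_T\leq\int f\,d\nu_\chi .
\]
For every $\eps>0$ there is $c>0$ such that only $O(T^{2-c})$ zeros in
$\mathcal Z(T)$ satisfy $|\RE\rho-\frac12|>\lambda_1+\eps$.
\end{thmalph}

The other half extends, in a weaker form, beyond Anosov representations. Let
$\mathcal{QF}\subset\Hom(\Gamma,\SL_2(\C))$ be the set of quasi-Fuchsian
representations.

\begin{thmalph}[see Theorem~\ref{thm:closure}]\label{D}
\begin{enumerate}[(i)]
\item Let $\chi_z\colon\Gamma\to\SL_2(\C)$ depend holomorphically on a complex
variable $z$, and let $U$ be a connected open set on which $\chi_z\in\mathcal{QF}$.
For all $z\in\partial U$ outside a polar set, $\nu_{\chi_z}$ is a limit point of
$\nu_T$.
\item For a set of positive measure of irreducible representations outside
$\overline{\mathcal{QF}}$, we have $\limsup_T\int|x|\,d\nu_T>0$. Thus a positive
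proportion of the zeros stays away from the critical line along a sequence of
heights.
\end{enumerate}
\end{thmalph}

We expect that $\nu_T\to\nu_\chi$ for every $\chi$, but we do not prove this. For a
general representation we obtain only Theorem~\ref{C}, and we do not know whether
the exceptional set in Theorem~\ref{A}(ii) is empty.

\paragraph{Relation to previous results.}
The twisted Laplacian and its trace formula are due to M\"uller \cite{Mu}. Much of
the work following \cite{FS} concerns the point $s=0$; see \cite{HT} and the survey
\cite{Sp}. For $d=1$, the high zeros are governed by the theory of the damped wave
equation. Sj\"ostrand \cite{Sj} proved that almost all eigenfrequencies concentrate
on a single line, and Anantharaman \cite{An} obtained a power saving and applied it
to characters of $\Gamma$.

For $d>1$, the closest results are those of Klein and of Naud and Spilioti. Klein
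\cite{Kl} showed for the vectorial damped wave equation that almost all
eigenfrequencies lie between the two extreme Lyapunov exponents. Naud and Spilioti
\cite{NS} confined the spectrum of the twisted Laplacian to explicit parabolas, in
particular for the representations in Corollary~\ref{B}. These results bound the
spectrum from outside. As far as we know, its distribution between the extreme
exponents was known only when $Z(s;\chi)$ factors explicitly. Theorem~\ref{C}
strengthens Klein's bound, and Theorem~\ref{A} determines the distribution.

The difficulty is to show that eigenvalues of a non-normal operator are
\emph{present} in a given region. This is often achieved by adding a random
potential, as in \cite{BS}. We add no perturbation and use only the finitely many
parameters of $\chi$. The idea of spreading a spectral lower bound from one example
to a generic parameter by plurisubharmonicity comes from Christiansen and Hislop
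\cite{CH}. The potential theory of Lyapunov exponents of surface group
representations was developed by Deroin and Dujardin \cite{DD}.

\paragraph{Outline of the proof.}
We work with $H=\Lambda+A$, a square root of the twisted Laplacian, where $\Lambda$
is self-adjoint and $A$ is bounded. An orthonormal system triangularizing $H$
satisfies a local Weyl law. We apply this after changing the inner product by the
observability Gramian of linear control theory, which replaces the averaging used
in \cite{Sj}. This bounds weighted sums of $(\IM\mu-\sigma)_+$ over the eigenvalues
$\mu$ by $\sum_j(\lambda_j-\sigma)_+$.

Up to a negligible error, the first sum is plurisubharmonic in the parameters. The
second is pluriharmonic when the cocycle is dominated and $\sigma$ lies in the
corresponding gap. Equality at one parameter therefore propagates. For a uniformly
hyperbolic cocycle, a strip free of high eigenvalues makes both sums harmonic, and
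we deform $H$ to a triangular operator. For a general Hitchin representation, the
growth rates of different indices on closed geodesics fill intervals that may
overlap, so this strip is not available. There we propagate from the Fuchsian
representation, at the cost of a pluripolar set.

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} collects the facts we use about cocycles and operators.
Section~\ref{sec:spec} contains the spectral estimates, on a negatively curved
manifold of any dimension. In Section~\ref{sec:zeta} we apply them to the zeta
function.

\section{Preliminaries}\label{sec:prelim}

In this section and the next, $X$ is a compact connected Riemannian manifold of
dimension $n\geq2$ and negative curvature. The letters $C,c$ denote positive
constants that may change from line to line.

\subsection{Cocycles and Lyapunov exponents}

Let $\phi_t$ be the geodesic flow on $SX\cong S^*X$ and $m$ the Liouville
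probability measure. The flow is ergodic. By \cite{Ki}, for every continuous $\psi$
and $\eps>0$,
\begin{equation}\label{LD}
m\Big\{\frac1t\int_0^t\psi\circ\phi_\tau\,d\tau>\int\psi\,dm+\eps\Big\}\leq Ce^{-ct}.
\end{equation}

Let $E\to X$ be a Hermitian bundle of rank $d$ with a unitary connection $\nabla$.
We pull both back to $SX$ and write $\nabla_\phi$ for the derivative along the flow.
A section $a\in C^\infty(SX,\End E)$ defines a cocycle
$G_t(v)\colon E_v\to E_{\phi_tv}$, the solution operator of $\nabla_\phi u=-iau$.
Let $\lambda_1\geq\dots\geq\lambda_d$ be its Lyapunov exponents with respect to $m$,
put $\lambda_0=\infty$ and $\lambda_{d+1}=-\infty$, and set
\[
F(\sigma)=\sum_{j=1}^d(\lambda_j-\sigma)_+ .
\]
If $E'$ is a continuous invariant subbundle with orthogonal projection $\pi$, the
sum of the exponents on $E'$ is
\begin{equation}\label{sumrule}
\frac1t\int\log\big|\det G_t|_{E'}\big|\,dm=\int\tr(\pi\IM a)\,dm,
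\qquad \IM a=\frac{a-a^*}{2i}.
\end{equation}

Consider a continuous invariant splitting $E=E^1\oplus E^2$, with $E^1$ of rank $p$.
The cocycle is \emph{$p$-dominated} if there is such a splitting with
\[
\|G_t|_{E^2_v}\|\,\|(G_t|_{E^1_v})^{-1}\|\leq Ce^{-ct}\qquad(t\geq0).
\]
It is \emph{hyperbolic at level $\sigma$} if moreover
$\|G_t|_{E^2}\|\leq Ce^{(\sigma-c)t}$ and $\|G_{-t}|_{E^1}\|\leq Ce^{-(\sigma+c)t}$.
Every cocycle is regarded as $0$-dominated and $d$-dominated. In the $p$-dominated
case, the exponents on $E^1$ are $\lambda_1,\dots,\lambda_p$, and the \emph{gap}
$J_p=(\lambda_{p+1},\lambda_p)$ is non-empty.

Domination and hyperbolicity are $C^0$-open conditions on $a$, and the splitting
depends continuously on $a$. In a holomorphic family it depends holomorphically on
the parameter, and $\lambda_1+\dots+\lambda_p$ is pluriharmonic \cite{Ru}. In an
arbitrary holomorphic family, $\lambda_1+\dots+\lambda_k$ is plurisubharmonic for
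each $k$, being the decreasing limit of
$2^{-l}\int\log\|\bigwedge^kG_{2^l}\|\,dm$. Hence so is $F(\sigma)$.

\subsection{First order operators}

Let $\Lambda=(1+\nabla^*\nabla)^{1/2}$, let $\Psi^k$ denote the classical
pseudodifferential operators of order $k$ on $E$, and fix a continuous linear
quantization $\Op\colon C^\infty(SX,\End E)\to\Psi^0$ commuting with adjoints. We
use the standard calculus. Each seminorm of a product or remainder is bounded in
terms of finitely many seminorms of the factors, and $i[\Lambda,\Op(b)]$ has
principal symbol $\nabla_\phi b$. With $c_X=n!(2\pi)^{-n}\Vol(B^*X)$ and a fixed
integer $k$,
\begin{equation}\label{weyl}
\frac{\tr(\Op(b)e^{-\Lambda/T})}{c_XT^n}=\int\tr b\,dm+O(\|b\|_{C^k}T^{-1/2}),
\qquad \tr(\Lambda^{-1}e^{-\Lambda/T})=O(T^{n-1}).
\end{equation}

We study operators
\begin{equation}\label{H}
H=\Lambda+A,\qquad A\in\Psi^0 .
\end{equation}
The \emph{cocycle of $H$} is the one defined by the principal symbol $a$ of $A$. If
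$B\in\Psi^0$ has principal symbol $b$, then $i(H^*B-BH)\in\Psi^0$ has principal
symbol
\begin{equation}\label{dot}
\dot b:=\nabla_\phi b+ia^*b-iba=\frac d{dt}\Big|_{t=0}G_t^*(b\circ\phi_t)G_t .
\end{equation}
The spectrum of $H$ is discrete and lies in the half-strip
$\RE\mu\geq-\|A\|$, $|\IM\mu|\leq\|A\|$. We list the eigenvalues $\mu_j$ with
algebraic multiplicity, and define
\[
w_j=e^{-\RE\mu_j/T},\qquad
F_T(\sigma)=\frac1{c_XT^n}\sum_jw_j(\IM\mu_j-\sigma)_+ .
\]
Let $\hat\nu_T$ be the normalized counting measure of the numbers $\IM\mu_j$ with
$\RE\mu_j\leq T$. To pass from the weights $w_j$ to sharp cutoffs we use Karamata's
theorem: if $c_j\geq0$ and $T^{-n}\sum w_jc_j\to\ell$, then
$T^{-n}\sum_{\RE\mu_j\leq T}c_j\to\ell/n!$.

\subsection{The twisted Laplacian}\label{sec:lap}

Let $E=E_\chi$ be flat. Write its flat connection as $\nabla+\omega$, with $\nabla$
unitary for some metric. The twisted Laplacian is
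$\Delta_\chi^\sharp=-\tr(\nabla+\omega)^2$. It differs from $\nabla^*\nabla$ by a
first order operator with symbol $-2i\omega(\xi)$. For a large constant $c_0$,
Seeley's theorem \cite{Se} shows that
\[
H_\chi=(\Delta_\chi^\sharp+c_0)^{1/2}
\]
has the form \eqref{H} with $a(v)=-i\omega(v)$. Its cocycle is therefore flat
parallel transport. The flip $v\mapsto-v$ preserves $m$ and inverts this cocycle,
so
\begin{equation}\label{flip}
\lambda_j=-\lambda_{d+1-j}.
\end{equation}
The cocycle is $p$-dominated precisely when $\chi$ is $p$-Anosov \cite{La,BPS}.

For a holomorphic family $\chi_z$, the bundles can locally be identified so that
$\omega$, and hence $A\in\Psi^0$, depends holomorphically on $z$. Changing $c_0$
moves $\mu_j$ by $O(1/|\mu_j|)$ and changes $F_T$ by $O(1/T)$. Such local
descriptions will therefore suffice.

\section{Spectral asymptotics}\label{sec:spec}

\subsection{A local Weyl law for Schur systems}

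A \emph{Schur system} for $H$ is an orthonormal family $(e_j)$ in its domain with
\[
\langle He_j,e_j\rangle=\mu_j,\qquad
\langle e^{-tH}e_j,e_j\rangle=e^{-t\mu_j}\quad(t>0).
\]
One is obtained by applying the Gram--Schmidt process to Jordan chains. We do not
need completeness. In the next lemma $A$ may be any bounded operator.

\begin{lem}\label{lem:schur}
Let $T\geq1+\|A\|$, let $(e_j)$ be a Schur system for $\Lambda+A$, and let
$M=\Op(b)+R$ with $\Lambda R$ bounded. Then
\[
\frac1{c_XT^n}\sum_jw_j\langle Me_j,e_j\rangle=\int\tr b\,dm
+O\Big((1+\|A\|)^{1/2}(\|b\|_{C^k}+\|\Lambda R\|)T^{-1/2}\Big).
\]
\end{lem}

\begin{proof}
Write $\|\cdot\|_q$ for the Schatten norms. The Dyson series and H\"older's
inequality give
\begin{equation}\label{dyson}
\|e^{-tH}-e^{-t\Lambda}\|_q\leq(e^{t\|A\|}-1)\|e^{-t\Lambda}\|_q\qquad(q=1,2).
\end{equation}
Put $\eta=\|A\|/T$, $W=\tr e^{-\Lambda/T}$, $K=e^{-H/2T}$, $K_0=e^{-\Lambda/2T}$ and
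\[
D=\sum_je^{-\mu_j/2T}\langle\,\cdot\,,e_j\rangle e_j .
\]
The operator $D$ is the orthogonal projection of $K$, in the Hilbert--Schmidt space,
onto the operators diagonal in $(e_j)$. Hence
$\|K-D\|_2^2=\|K\|_2^2-\|D\|_2^2$. By \eqref{dyson} and Lidskii's theorem,
\[
\|K\|_2^2\leq(1+C\eta)W,\qquad
\|D\|_2^2=\sum w_j\geq|\tr e^{-H/T}|\geq(1-C\eta)W .
\]
Thus $\|D-K_0\|_2\leq C(\eta W)^{1/2}$ and $\|DD^*-K_0^2\|_1\leq C\eta^{1/2}W$. The
sum in the lemma is $\tr(MDD^*)$, so the claim follows from \eqref{weyl}.
\end{proof}

Taking $M=1$ and $M=\IM A+\|A\|$, and using \eqref{sumrule} and Karamata's theorem,
we obtain
\begin{equation}\label{mean}
\#\{\RE\mu_j\leq T\}\sim\frac{d\,c_X}{n!}T^n,\qquad
\int x\,d\hat\nu_T\to\frac1d\sum_j\lambda_j .
\end{equation}

\subsection{Upper bounds}

For $\sigma\in\R$ and $t\geq1$, define the Gramian and its mean logarithmic volume
by
\[
g_t=\int_0^te^{-2\sigma\tau}G_\tau^*G_\tau\,d\tau,\qquad
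\Phi(t)=\frac12\int\log\det g_t\,dm .
\]

\begin{prop}\label{prop:gram}
For each $t\geq1$ there are numbers $c_j\geq(\IM\mu_j-\sigma)_+$, independent of
$T$, such that
\[
\frac1{c_XT^n}\sum_jw_jc_j=\Phi'(t)+O(e^{Ct}T^{-1/4})\qquad(T\geq Ce^{Ct}).
\]
The constants are uniform for $(A,\sigma)$ in bounded subsets of $\Psi^0\times\R$.
\end{prop}

\begin{proof}
Replacing $A$ by $A-i\sigma$, we assume $\sigma=0$. Call a symbol or operator
\emph{controlled} if each of its seminorms is $O(e^{Ct})$. We have
$g_t\geq g_1\geq c$, and the symbols $b=g_t^{1/2}$ and
$q=(G_t^*G_t)^{1/2}b^{-1}$ are controlled. Choose $\beta>0$, independent of $t$,
with $b\geq2\beta$. Then $\Op(b)-\beta-\Op(\sqrt{b-\beta})^2$ is controlled in
$\Psi^{-1}$. So for a suitable $K=O(e^{Ct})$,
\[
B:=\Op(b)+K\Lambda^{-1}\geq\beta .
\]
The operator
\[
H_B=BHB^{-1}=\Lambda+([B,\Lambda]+BA)B^{-1}
\]
has the same eigenvalues as $H$, and $\|H_B-\Lambda\|=O(e^{Ct})$.

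Since $G_s^*(g_t\circ\phi_s)G_s=\int_s^{s+t}G_\tau^*G_\tau\,d\tau$, we have
$\dot g_t=G_t^*G_t-1$. Put $Q=\Op(q)$. By \eqref{dot},
\[
R_0:=i(H^*B^2-B^2H)-BQ^*QB+1
\]
is controlled in $\Psi^{-1}$. Multiplying by $B^{-1}$ on both sides gives
\[
2\IM H_B=Q^*Q-B^{-2}+R,\qquad R=B^{-1}R_0B^{-1}.
\]
The identity $\Lambda B^{-1}=B^{-1}\Lambda-B^{-1}[\Lambda,B]B^{-1}$ shows that
$\|\Lambda R\|=O(e^{Ct})$. For a Schur system of $H_B$ it follows that
\[
\IM\mu_j\leq c_j:=\tfrac12\|Qe_j\|^2+\tfrac12\|\Lambda R\|\,\|\Lambda^{-1}e_j\| .
\]
Apply Lemma~\ref{lem:schur} with $M=Q^*Q$. The main term is $\Phi'(t)$, because
\[
\tr(q^*q)=\tr(g_t^{-1}G_t^*G_t)=\partial_t\log\det g_t .
\]
The second summand of $c_j$ contributes $O(e^{Ct}T^{-1/4})$, by the Cauchy--Schwarz
inequality and the lemma with $M=\Lambda^{-2}$.
\end{proof}

\begin{thm}\label{thm:convex}
For every $H$ as in \eqref{H} and every convex $f$,
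\[
\limsup_{T\to\infty}\int f\,d\hat\nu_T\leq\frac1d\sum_jf(\lambda_j).
\]
\end{thm}

\begin{proof}
By Proposition~\ref{prop:gram} and Karamata's theorem,
\[
\limsup_{T\to\infty}\ d\int(x-\sigma)_+\,d\hat\nu_T
\leq\inf_{t\geq1}\Phi'(t)\leq\limsup_{t\to\infty}\frac{\Phi(t)}t .
\]
For almost every $v$, Oseledets' theorem gives a basis $u_1,\dots,u_d$ of $E_v$ with
$t^{-1}\log\|G_tu_j\|\to\lambda_j$. By Hadamard's inequality,
\[
\det g_t(v)\leq C(v)\prod_j\int_0^te^{-2\sigma\tau}\|G_\tau u_j\|^2d\tau .
\]
So $\limsup(2t)^{-1}\log\det g_t\leq F(\sigma)$ almost everywhere. Since
$|\log\det g_t|\leq Ct$, Fatou's lemma gives $\limsup\Phi(t)/t\leq F(\sigma)$.

This proves the theorem for $f=(x-\sigma)_+$. Affine $f$ are covered by
\eqref{mean}. On a compact interval, every convex function on $\R$ is a uniform
limit of positive combinations of these.
\end{proof}

In a dominated gap the bound holds with a power saving.

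\begin{prop}\label{prop:rate}
Suppose that the cocycle of $H=\Lambda+A$ is $p$-dominated, $0\leq p\leq d$, and let
$I\subset J_p$ be compact. For all operators in a neighbourhood of $A$ in a
continuous finite-dimensional family, $I$ still lies in the gap, and uniformly
\begin{equation}\label{upper}
F_T(\sigma)\leq F(\sigma)+CT^{-c}\qquad(\sigma\in I).
\end{equation}
\end{prop}

\begin{proof}
We replace $G_t$ by $e^{-\sigma t}G_t$, so that the exponents are positive on $E^1$
and negative on $E^2$. By the subadditive ergodic theorem, there is $t_1$ such that
$\psi=t_1^{-1}\log\|G_{t_1}|_{E^2}\|$ has negative mean. Averaging
submultiplicativity over the starting time gives
\[
\log\|G_\tau|_{E^2}\|\leq\int_0^\tau\psi\circ\phi_s\,ds+C .
\]
Taking $t_1$ large and increasing $\psi$ slightly, we make this hold for all
$\sigma\in I$ and all nearby $A$, with one function $\psi$ of negative mean. The
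same applies to $G_{-\tau}|_{E^1}$. In particular $I$ remains in the gap. By
\eqref{LD}, there are $\kappa>0$ and sets $\Omega_t$ with
$m(SX\setminus\Omega_t)\leq Ce^{-ct}$ on which
\begin{equation}\label{good}
\|G_\tau|_{E^2}\|,\ \|G_{-\tau}|_{E^1}\|\leq e^{\kappa(t/4-\tau)}
\qquad(0\leq\tau\leq t+1).
\end{equation}
Indeed, \eqref{good} is automatic when $\tau/t$ is small, and for the other $\tau$
we use a union bound over integer times.

Define Hermitian forms on $E^1$ and $E^2$ by
\[
\gamma_t^1(u)=\int_0^t\|G_{-\tau}u\|^2d\tau,\qquad
\gamma_t^2(u)=\int_0^t\|G_\tau u\|^2d\tau .
\]
They are bounded below by a positive constant. Write the form $g_t(v)$ in the
coordinates $(G_tu^1,u^2)\in E^1_{\phi_tv}\oplus E^2_v$. Its diagonal blocks are
$\gamma^1_t(\phi_tv)$ and $\gamma_t^2(v)$. If $v,\phi_tv\in\Omega_t$, its
off-diagonal blocks have norm at most $te^{-\kappa t/2}$ by \eqref{good}. For such
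$v$,
\[
\log\det g_t(v)=2\log\big|\det G_t|_{E^1_v}\big|+\log\det\gamma^1_t(\phi_tv)
+\log\det\gamma^2_t(v)+\theta(v)+O(e^{-ct}),
\]
where the bounded function $\theta$ depends only on the angles between $E^1_v$ and
$E^2_v$. For the remaining $v$, all terms are $O(t)$. Moreover
$\gamma^i_{t+1}-\gamma^i_t=O(e^{-ct})$ on $\Omega_t$. Integrating, and using
\eqref{sumrule} and the invariance of $m$, we find
\[
\Phi(t+1)-\Phi(t)=F(\sigma)+O(e^{-ct}).
\]
So $\Phi'(t')\leq F(\sigma)+Ce^{-ct}$ for some $t'\in[t,t+1]$. Apply
Proposition~\ref{prop:gram} at $t'$, with $t$ a small multiple of $\log T$.
\end{proof}

For a $p$-dominated cocycle, we say that $H$ has the \emph{gap property at $p$} if
for each compact $I\subset J_p$ there is $c>0$ with $F_T=F+O(T^{-c})$ on $I$.

The function $F-F_T$ is concave on $J_p$, since $F$ is affine there. If
\eqref{upper} holds on an interval $I$ and $\sigma,\sigma'$ are interior points,
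concavity gives
\begin{equation}\label{concave}
0\leq(F-F_T)(\sigma')+CT^{-c}\leq C'\big((F-F_T)(\sigma)+CT^{-c}\big),
\end{equation}
with $C'$ depending only on $I$ and $\sigma$. So the gap property follows from the
lower bound $F_T(\sigma)\geq F(\sigma)-CT^{-c}$ at a single $\sigma\in J_p$. In
particular it always holds at $p=0$, because $F_T\geq0$. It also holds at $p=d$, by
Lemma~\ref{lem:schur} with $M=\IM A-\sigma$.

\begin{lem}\label{lem:count}
If $H$ has the gap property at $p$, then for compact $I\subset J_p$ and
$\sigma\in J_p$,
\begin{align*}
\#\{\RE\mu_j\leq T,\ \IM\mu_j\in I\}&=O(T^{n-c}),\\
\#\{\RE\mu_j\leq T,\ \IM\mu_j>\sigma\}&=\frac{p\,c_X}{n!}T^n+o(T^n).
\end{align*}
\end{lem}

\begin{proof}
Fix a small $h>0$. The second difference of $(x-\sigma)_+$ in $\sigma$, with step
$h$, is non-negative, and is at least $h/2$ when $|x-\sigma|\leq h/2$. The second
difference of $F$ vanishes in the gap. Since $w_j\geq1/e$ for $\RE\mu_j\leq T$, the
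first claim follows.

Next, $h^{-1}((x-\sigma)_+-(x-\sigma-h)_+)$ lies in $[0,1]$ and equals
$1_{x>\sigma}$ outside $[\sigma,\sigma+h]$. The corresponding difference quotient of
$F$ is $p$. Karamata's theorem and the first claim give the second.
\end{proof}

\subsection{Subharmonicity}

\begin{lem}\label{lem:sub}
Let $A_z$ be a bounded holomorphic family of bounded operators, for $z$ in a disc.
Let $\mathcal O$ be an open subset of a half-strip $\RE\mu>-C$, $|\IM\mu|<C$, whose
boundary contains no eigenvalue of $\Lambda+A_z$ for any $z$. If $f$ is continuous
and subharmonic on $\mathcal O$ and $f=O(e^{-c\RE\mu})$, then
$\sum_{\mu_j(z)\in\mathcal O}f(\mu_j(z))$ is continuous and subharmonic in $z$. If
$f$ is harmonic, so is the sum.
\end{lem}

\begin{proof}
Suppose first that $f$ vanishes for large $\RE\mu$. Locally in $z$, the relevant
eigenvalues are the roots of a monic polynomial with holomorphic coefficients. The
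sum of a continuous subharmonic function over such roots is continuous and
subharmonic.

In general, put $f_\eps=f+\eps\RE e^{-c'\mu}$. For $c'$ small, $f_\eps$ is positive
when $\RE\mu\geq R$, for some $R=R(\eps)$. For small $\delta>0$, the function equal
to $f_\eps-\delta$ on $\RE\mu\leq R+1$ and to $(f_\eps-\delta)_+$ on $\RE\mu\geq R$
is well defined and subharmonic, and it vanishes for large $\RE\mu$. Let
$\delta\to0$ and then $\eps\to0$. The sums converge uniformly, because
\[
\sum_je^{-t\RE\mu_j}\leq\|e^{-tH}\|_1\leq e^{t\|A_z\|}\tr e^{-t\Lambda}
\qquad(t>0)
\]
by \eqref{dyson}. For the last claim, apply the result to $\pm f$.
\end{proof}

We apply this to the positive part of the harmonic function
\[
h_T(\mu)=-T\IM e^{-(\mu-i\sigma)/T}=Te^{-\RE\mu/T}\sin\frac{\IM\mu-\sigma}T .
\]
For a holomorphic family $H_z$, the function
\begin{equation}\label{uT}
u_T(z):=\frac1{c_XT^n}\sum_jh_T(\mu_j(z))_+=F_T(\sigma)+O(T^{-2})
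\end{equation}
is continuous and plurisubharmonic. The error term is locally uniform in $z$.

\subsection{Lower bounds}

\begin{thm}\label{thm:hyp}
If the cocycle of $H$ is hyperbolic at level $\sigma$, with $E^1$ of rank $p$, then
$H$ has the gap property at $p$.
\end{thm}

\begin{proof}
We may assume $\sigma=0$.

\emph{Step 1: a strip without high eigenvalues.} Put
$b=\int_{-t}^t\operatorname{sgn}(\tau)G_\tau^*G_\tau\,d\tau$. By hyperbolicity,
$\dot b=G_t^*G_t+G_{-t}^*G_{-t}-2$ is positive definite for a large fixed $t$. Let
$Hu=\mu u$ with $\|u\|=1$. Then $\|\Lambda^{-1}u\|\leq C/|\mu|$, so \eqref{dot} and
G\aa rding's inequality give
\[
2\IM\mu\,\langle\Op(b)u,u\rangle
=\big\langle i(H^*\Op(b)-\Op(b)H)u,u\big\rangle\geq c-C/|\mu| .
\]
Hence $|\IM\mu|\geq c$ whenever $\RE\mu\geq R$, for some $R$. This is uniform over
bounded sets of operators in $\Psi^0$ whose principal symbols are $C^0$-close to
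$a$.

\emph{Step 2: a deformation.} Let $\pi^1$ be the orthogonal projection onto $E^1$.
It is continuously differentiable along the flow, and invariance of $E^1$ means
\[
(1-\pi^1)(-i\nabla_\phi\pi^1+a\pi^1)=0 .
\]
Approximate $\pi^1$ uniformly by a smooth Hermitian section, average along the flow
for a short time, and take a spectral projection. This gives a smooth orthogonal
projection $\pi$ such that $\pi-\pi^1$ and $\nabla_\phi(\pi-\pi^1)$ are uniformly as
small as we wish. Let $\Pi\in\Psi^0$ be an orthogonal projection with principal
symbol $\pi$, for instance a spectral projection of $\Op(\pi)$. The operator
\[
K=(1-\Pi)H\Pi=(1-\Pi)([\Lambda,\Pi]+A\Pi)\in\Psi^0
\]
has the small principal symbol $(1-\pi)(-i\nabla_\phi\pi+a\pi)$. For $|z|\leq2$, the
cocycle of $H_z=H-zK$ is therefore hyperbolic at level $0$, and Step~1 applies
uniformly. In particular $F(0)$ is a harmonic function of $z$.

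\emph{Step 3: the lower bound at $z=1$.} The operator $H_1$ preserves $\ran\Pi$. Its
cocycle preserves $\ran\pi$, which is close to $E^1$ and hence is the expanding
bundle of this cocycle. By triangularity, $H_1$ has the same eigenvalues as
\[
H'=\Pi H\Pi+(1-\Pi)H(1-\Pi),
\]
which is again of the form \eqref{H}. Take as Schur system of $H'$ the union of
Schur systems of its two blocks, and put $M=\Pi(\IM A)\Pi$. Then
$\langle Me_j,e_j\rangle$ equals $\IM\mu_j$ in the first block and $0$ in the
second. By Lemma~\ref{lem:schur} and \eqref{sumrule}, at $z=1$ we have
\[
F_T(0)\geq\int\tr(\pi\IM a)\,dm-CT^{-1/2}=F(0)-CT^{-1/2}.
\]

\emph{Step 4: return to $z=0$.} Each $z_0\in[0,1]$ is the centre of a disc on which
some line $\RE\mu=R'$, with $R'>R$, contains no eigenvalue of $H_z$. The disc does
not depend on $T$. By Step~1, Lemma~\ref{lem:sub} applies to $h_T$ on the part of
the half-strip where $\RE\mu>R'$ and $\IM\mu>0$. The eigenvalues with $\RE\mu<R'$
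contribute $O(T^{-n})$ to $u_T$. So on this disc, $u_T$ is a harmonic function plus
$O(T^{-n})$.

By \eqref{upper} and \eqref{uT}, the function $F(0)-u_T+CT^{-c}$ is, up to
$O(T^{-n})$, non-negative and harmonic on the disc. It is $O(T^{-c})$ at $z=1$.
Harnack's inequality along a finite chain of such discs shows that it is
$O(T^{-c})$ at $z=0$. By \eqref{concave}, this proves the gap property.
\end{proof}

Without Step 1 we lose harmonicity, but we keep enough to treat almost every
parameter. We call a countable union of locally pluripolar sets pluripolar.

\begin{thm}\label{thm:dom}
Let $H_z$ be a holomorphic family over a connected complex manifold $\Omega$, all of
whose cocycles are $p$-dominated. If $H_z$ has the gap property at $p$ for one $z$,
then it has this property for all $z$ outside a pluripolar set.
\end{thm}

\begin{proof}
Call a pair $(D,\sigma)$ \emph{admissible} if $D$ is a coordinate ball, $\sigma$
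lies in the gap for all $z$ in the concentric ball $3D$, and \eqref{upper} and
\eqref{uT} hold uniformly there. By Proposition~\ref{prop:rate}, such balls cover
$\Omega$. On $3D$ we have $F(\sigma)=\lambda_1+\dots+\lambda_p-p\sigma$, which is
pluriharmonic. So for suitable $C,c$,
\[
v_T=F(\sigma)-u_T+CT^{-c}
\]
is non-negative, continuous and plurisuperharmonic on $3D$. Call the pair
\emph{good} if $\inf_Dv_T=O(T^{-c'})$ for some $c'>0$. Each point of $D$ is the
centre of a ball lying between $D$ and $3D$. The mean value inequality therefore
gives, for a good pair,
\begin{equation}\label{L1}
\int_Dv_T=O(T^{-c'}).
\end{equation}

Let $(D,\sigma)$ be good and $(D',\sigma')$ admissible, with
$D\cap D'\neq\emptyset$. Choose a small ball $D''\subset D\cap D'$ on which
\eqref{upper} holds uniformly on an interval containing $\sigma$ and $\sigma'$ in
its interior. By \eqref{L1}, there are points $z_T\in D''$ with
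$v_T(z_T)=O(T^{-c'})$. By \eqref{concave}, the corresponding function for $\sigma'$
is also bounded by a negative power of $T$ at $z_T$. So $(D',\sigma')$ is good. A
good pair exists by hypothesis and $\Omega$ is connected, so all admissible pairs
are good.

Fix one, and put $T_l=l^N$ with $Nc'>2$. By \eqref{L1},
\[
V=\sum_{l\gg1}T_l^{c'/2}v_{T_l}
\]
is integrable on $D$. As an increasing limit of plurisuperharmonic functions it is
plurisuperharmonic, so $\{V=\infty\}$ is pluripolar. Outside this set,
$F_{T_l}(\sigma)\geq F(\sigma)-C_zT_l^{-c''}$ for some $c''>0$. Now
$T^nF_T(\sigma)$ increases with $T$, up to an error $O(1)$ from the finitely many
$\mu_j$ with negative real part, and $T_{l+1}/T_l=1+O(T_l^{-1/N})$. The lower bound
thus extends to all $T$, with a smaller exponent. This gives the gap property, and
countably many balls $D$ cover $\Omega$.
\end{proof}

Finally we pass to the boundary of the hyperbolic locus. For a holomorphic family
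and fixed $\sigma$, put
\[
u(z)=\limsup_{T\to\infty,\ T\in\mathbb N}F_T(\sigma).
\]
By \eqref{uT} and the theorem on negligible sets \cite{Ran,Kli}, the upper
semicontinuous regularization $u^*$ is plurisubharmonic, and $u=u^*$ outside a
pluripolar set. Since $F_T$ is an Abel mean of the sharp sums,
Theorem~\ref{thm:convex} gives
\begin{equation}\label{sandwich}
u(z)\leq\limsup_{T\to\infty}\ d\int(x-\sigma)_+\,d\hat\nu_T\leq F(\sigma).
\end{equation}

\begin{thm}\label{thm:closure}
Let $H_z$ be a holomorphic family over a plane domain. Suppose that its cocycles are
hyperbolic at level $\sigma$ on a connected open set $U$. Then equality holds in
\eqref{sandwich} for all $z\in\overline U$ outside a polar set. If $d=2$,
$\sigma=0$ and $\lambda_2=-\lambda_1$, then for these $z$ the measure
$\frac12(\delta_{\lambda_1}+\delta_{\lambda_2})$ is a limit point of $\hat\nu_T$.
\end{thm}

\begin{proof}
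By Theorem~\ref{thm:hyp}, $u=F(\sigma)$ on $U$. A connected set with more than one
point is non-thin at each point $z_0$ of its closure \cite[Section~3.8]{Ran}. As
$F(\sigma)$ is subharmonic in $z$,
\[
u^*(z_0)\geq\limsup_{U\ni z\to z_0}F(\sigma)=F(\sigma)\big|_{z=z_0}.
\]
This proves the first claim.

For the second, choose a limit point $\nu$ with $2\int x_+\,d\nu=F(0)$. By
Theorem~\ref{thm:convex}, the convex function $\tau\mapsto2\int(x-\tau)_+\,d\nu$ is
at most $F(\tau)$. It touches $F$ at $0$, so it equals $F$ on
$[\lambda_2,\lambda_1]$. Outside this interval it equals $F$ by \eqref{mean} and
positivity. Its second derivative determines $\nu$.
\end{proof}

\begin{rmrk}
The theorem also applies to cocycles coming from indiscrete groups. Let $\chi$ be
any representation into $\mathrm{SU}(1,1)$. Write the parallel Hermitian form as
$\langle J\cdot,\cdot\rangle$ with $J=J^*=J^{-1}$, and put $H_z=H_\chi+zJ$. Along
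the cocycle, $\frac d{dt}\langle Ju,u\rangle=2\IM z\,\|u\|^2$. So the cocycle is
hyperbolic at level $0$ for $\IM z>0$, as in the theory of monotonic cocycles
\cite{AK}. The conclusion of Theorem~\ref{thm:closure} therefore holds for almost
every real $z$. It says nothing about the particular value $z=0$.
\end{rmrk}

\section{Twisted Selberg zeta functions on compact hyperbolic surfaces}
\label{sec:zeta}

\subsection{Zeros and eigenvalues}

Let $X=\Gamma\backslash\H^2$ again. By \cite{FS}, the divisor of $Z(s;\chi)$
consists of zeros at the non-positive integers and of the points $\frac12\pm ir_j$,
where $\frac14+r_j^2$ runs over the eigenvalues of $\Delta^\sharp_\chi$ with
algebraic multiplicity. Taking $\RE r_j\geq0$, we have $r_j=\mu_j+O(1/|\mu_j|)$ for
the eigenvalues $\mu_j$ of $H_\chi$. So, with finitely many exceptions, the zeros in
the upper half plane can be listed as $\rho_j$ with
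\begin{equation}\label{dict}
\IM\rho_j=\RE\mu_j+o(1),\qquad \RE\rho_j-\tfrac12=-\IM\mu_j+o(1).
\end{equation}
By \eqref{flip}, $\nu_\chi$ is invariant under $x\mapsto-x$, so the sign in
\eqref{dict} is immaterial. The Gauss--Bonnet formula gives $c_X/2=g-1$.

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{C}]
The first claim follows from Theorem~\ref{thm:convex} and \eqref{dict}. The second
follows from Lemma~\ref{lem:count} for $p=0$ and $p=d$, because the eigenvalues lie
in a strip.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Lemma~\ref{lem:count} and \eqref{dict}, it suffices to prove the gap property for
$1\leq p\leq d-1$.

(i) A quasi-Fuchsian representation is $1$-Anosov. The bundle $E_\chi$ has a
parallel volume form, so $|\det G_t|$ is bounded above and below. In rank two,
domination then implies hyperbolicity at level $0$, and Theorem~\ref{thm:hyp}
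applies.

(ii) A Hitchin component $\mathcal H$ is a connected component of
$\Hom(\Gamma,\SL_d(\R))$ containing $\chi_0=\operatorname{Sym}^{d-1}\iota$, where
$\iota$ is a lift to $\SL_2(\R)$ of the inclusion of $\Gamma$, or a conjugate of
such a representation. By Labourie's theorem \cite{La}, its elements are absolutely
irreducible and $p$-Anosov for every $p$. Both conditions are open, and irreducible
representations are smooth points of $\Hom(\Gamma,\SL_d(\C))$. So $\mathcal H$ has a
connected neighbourhood $\Omega$ in this complex variety which is a manifold and
consists of representations that are $p$-Anosov for every $p$.

Over $SX$, the bundle $E_{\chi_0}$ is a sum of invariant lines on which $G_t$ acts,
in a suitable metric, with modulus $e^{t(d+1-2j)/2}$, $1\leq j\leq d$. So its
cocycle is hyperbolic at a level in each gap. Theorem~\ref{thm:hyp} gives all gap
properties for $\chi_0$, and Theorem~\ref{thm:dom} gives them outside a pluripolar
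subset of $\Omega$. In suitable local coordinates, $\mathcal H\subset\Omega$ is
$\R^N\subset\C^N$, and a pluripolar set meets $\R^N$ in a set of measure zero
\cite{Kli}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{B}]
An element of $\SL_2(\R)$ of norm $e^{r/2}$ moves the base point of $\H^2$ by the
distance $r$. Hence $\lambda_1=-\lambda_2=\frac12I(X,Y)$. By Thurston's inequality
\cite{Wo}, $I(X,Y)\geq1$, with equality only for $Y=X$. Now apply
Theorem~\ref{A}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
Part (i) follows from Theorem~\ref{thm:closure} and \eqref{dict}.

For (ii), consider $u$ and $u^*$, with $\sigma=0$, on the connected complex manifold
of irreducible representations into $\SL_2(\C)$. The closure of $\mathcal{QF}$ is a
proper subset, since it consists of discrete faithful representations. Choose a
coordinate ball $D$ disjoint from $\overline{\mathcal{QF}}$ whose boundary meets
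$\overline{\mathcal{QF}}$ at a point $z_0$. On non-elementary representations,
$\lambda_1$ is positive and continuous \cite{DD}. Since $u=\lambda_1$ on
$\mathcal{QF}$, we have $u^*(z_0)\geq\lambda_1(z_0)>0$.

Suppose that $u=0$ almost everywhere on $D$. Then $u^*=0$ on $D$. Restrict $u^*$ to
the complex line through $z_0$ and the centre of $D$. A disc is non-thin at its
boundary points, so $u^*(z_0)=0$, a contradiction. Thus $u>0$ on a subset of $D$ of
positive measure, and \eqref{sandwich} and \eqref{dict} complete the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} N.~Anantharaman, \emph{Spectral deviations for the damped wave
equation}, Geom. Funct. Anal. \textbf{20} (2010), 593--626.

\bibitem{AK} A.~Avila and R.~Krikorian, \emph{Monotonic cocycles}, Invent. Math.
\textbf{202} (2015), 271--331.

\bibitem{BPS} J.~Bochi, R.~Potrie and A.~Sambarino, \emph{Anosov representations and
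dominated splittings}, J. Eur. Math. Soc. \textbf{21} (2019), 3343--3414.

\bibitem{BS} W.~Bordeaux Montrieux and J.~Sj\"ostrand, \emph{Almost sure Weyl
asymptotics for non-self-adjoint elliptic operators on compact manifolds}, Ann. Fac.
Sci. Toulouse Math. \textbf{19} (2010), 567--587.

\bibitem{CH} T.~Christiansen and P.~D.~Hislop, \emph{The resonance counting function
for Schr\"odinger operators with generic potentials}, Math. Res. Lett. \textbf{12}
(2005), 821--826.

\bibitem{DD} B.~Deroin and R.~Dujardin, \emph{Lyapunov exponents for surface group
representations}, Comm. Math. Phys. \textbf{340} (2015), 433--469.

\bibitem{FS} J.~Frahm and P.~Spilioti, \emph{Twisted Ruelle zeta function at zero for
compact hyperbolic surfaces}, J. Number Theory \textbf{243} (2023), 38--61.

\bibitem{HT} T.~Humbert and Z.~Tao, \emph{Generic twisted Pollicott--Ruelle
resonances and zeta function at zero}, preprint, arXiv:2602.12166 (2026).

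\bibitem{Ki} Y.~Kifer, \emph{Large deviations in dynamical systems and stochastic
processes}, Trans. Amer. Math. Soc. \textbf{321} (1990), 505--524.

\bibitem{Kl} G.~Klein, \emph{Spectral asymptotics for the vectorial damped wave
equation}, preprint (2021).

\bibitem{Kli} M.~Klimek, \emph{Pluripotential theory}, Oxford University Press, 1991.

\bibitem{La} F.~Labourie, \emph{Anosov flows, surface groups and curves in projective
space}, Invent. Math. \textbf{165} (2006), 51--114.

\bibitem{Mu} W.~M\"uller, \emph{A Selberg trace formula for non-unitary twists}, Int.
Math. Res. Not. (2011), no.~9, 2068--2109.

\bibitem{NS} F.~Naud and P.~Spilioti, \emph{On the spectrum of twisted Laplacians and
the Teichm\"uller representation}, preprint (2022).

\bibitem{Ran} T.~Ransford, \emph{Potential theory in the complex plane}, Cambridge
University Press, 1995.

\bibitem{Ru} D.~Ruelle, \emph{Analyticity properties of the characteristic exponents
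of random matrix products}, Adv. Math. \textbf{32} (1979), 68--80.

\bibitem{Se} R.~T.~Seeley, \emph{Complex powers of an elliptic operator}, Proc.
Sympos. Pure Math. \textbf{10} (1967), 288--307.

\bibitem{Sj} J.~Sj\"ostrand, \emph{Asymptotic distribution of eigenfrequencies for
damped wave equations}, Publ. Res. Inst. Math. Sci. \textbf{36} (2000), 573--611.

\bibitem{Sp} P.~Spilioti, \emph{Twisted dynamical zeta functions and the Fried's
conjecture}, preprint, arXiv:2603.03156 (2026).

\bibitem{Wo} S.~A.~Wolpert, \emph{Thurston's Riemannian metric for Teichm\"uller
space}, J. Differential Geom. \textbf{23} (1986), 143--174.

\end{thebibliography}
\end{document}
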